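\documentclass[twoside,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}_q}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nm}[1]{\|#1\|_*}
\title[Long mollifiers and critical zeros]{Long mollifiers for Maass forms on $GL(n)$ with an application to zeros on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove unconditionally that, on harmonic average over Hecke--Maass cusp forms on $GL(n)$ of suitable large level, the proportion of zeros of $L(s,\pi)$ that are simple and lie on the critical line tends to $100\%$ as $n\to\infty$. The proof uses mollifiers whose length is an arbitrarily large power of the conductor.
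\end{abstract}
\maketitle

\section{Introduction}

Lau, Ng, Royer and Wang \cite{LNRW} proved a large sieve inequality of Elliott--Montgomery--Vaughan type for Maass forms on $GL(n)$. It shows that Hecke eigenvalues behave like independent random variables in sums whose length is a small power of the conductor, which is enough to study $L$-functions at $s=1$. Blomer \cite{Bl} and Jana \cite{Ja} have sharp large sieve inequalities on $GL(n)$ for sums about as long as the conductor.

For the Riemann hypothesis one needs much longer sums. Farmer \cite{Fa} conjectured that the mollified second moment of $\zeta(s)$ keeps its expected value for mollifiers of length $T^\theta$, for every $\theta$, and noted that this would put $100\%$ of the zeros on the critical line; see also \cite{BG}. Even for the family of all Dirichlet characters, the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS} stops at $\theta=1$. In degree one, other methods have recently given the proportion $2/3$ \cite{AF} and then a formal proof of the Riemann hypothesis for Dirichlet $L$-functions (see \cite{Ba}); we use neither. In higher degree much less is known. Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} obtained the proportion $1/3$ for the twists of a form on $PGL(2)$ and $1/9$ for the twists of a self-dual form on $PGL(3)$. We know of no positive proportion for a family of cusp forms of degree at least $4$.

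Here we show that every $\theta$ can be reached on $GL(n)$ once $n$ is large, and we deduce that the proportion of simple critical zeros can be made arbitrarily close to $1$. There are two obstacles. First, orthogonality is false for general sums longer than the conductor, because of the functional equations of the twists $L(s,\pi\times\sigma)$ by cusp forms $\sigma$ of small degree and small conductor. Second, no zero-free half-plane is known for $L(s,\sigma)$, so we cannot show that the usual mollifier avoids these twists. We therefore change the mollifier. Each prime receives a weight, close to $1$ in mean square, chosen so that the weighted primes are almost exactly orthogonal to all nontrivial $\sigma$. The new mollifier is as good as the old one in the random model, and its off-diagonal terms are negligible.

Fix $n\ge3$, a number $\Delta>0$, and a unitary supercuspidal representation $\varpi$ of $GL(n,\Q_2)$ whose central character is $-1$ at $-1$. For an odd prime $q$, let $\mathcal H_q$ be the set of unitary cuspidal representations $\pi$ of $GL(n,\A_\Q)$, with central character trivial on $\R_+$, such that
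\begin{itemize}
\item $\pi_\infty$ is spherical, with Langlands parameter $\|\mu_\pi\|\le\Delta$;
\item $\pi_2$ is an unramified twist of $\varpi$, and $\pi_q$ has conductor $q$;
\item $\pi$ is unramified at all other primes.
\end{itemize}
The condition at $2$ removes Eisenstein series and oldforms. We use the harmonic average
$$
\E X=\frac{\sum_{\pi\in\mathcal H_q}w_\pi X(\pi)}{\sum_{\pi\in\mathcal H_q}w_\pi},\qquad
w_\pi^{-1}=\operatorname*{Res}_{s=1}L(s,\pi\times\tilde\pi).
$$

Notation: $L$-functions are written without gamma factors, $\cL=\log q$, and $o(1)$ refers to $q\to\infty$ with all other parameters fixed.

\begin{theorem}\label{moment}
For every integer $\theta\ge10$ there are an integer $n_0$ and an infinite set $\mathcal Q$ of primes with the following property. Let $n\ge n_0$ and let $q\in\mathcal Q$ be sufficiently large. Then there are Dirichlet polynomials $M(s,\pi)$ of length at most $q^\theta$, with coefficients $q^{O(1)}$, such that $L(s,\pi)M(s,\pi)=1+o(1)$ for $\re s\ge10$, and
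\begin{gather}
\E|L(s,\pi)M(s,\pi)-1|^2\ll\frac1\theta,\qquad
\E|L(s,\pi)M(s,\pi)|^2\le1+O\Big(\frac1\theta\Big),\label{m1}\\
\E|L(s+\alpha/\cL,\pi)M(s,\pi)|^2\ll\theta\label{m2}
\end{gather}
uniformly for $s=\frac12+it$, $|t|\le\cL^3$, and complex $|\alpha|\le1$. The implied constants in \eqref{m1} and \eqref{m2} are absolute.
\end{theorem}

Our main application concerns the zeros. Let $N(T,\pi)$ count the nontrivial zeros $\beta+i\gamma$ of $L(s,\pi)$ with $|\gamma|\le T$, with multiplicity. Let $N_0^*(T,\pi)$ count those that are simple and have $\beta=\frac12$.

\begin{theorem}\label{zeros}
For every $\varepsilon>0$ there are an integer $n_0$ and an infinite set $\mathcal Q$ of primes such that, for every $n\ge n_0$ and all sufficiently large $q\in\mathcal Q$,
$$
\E N_0^*(T,\pi)\ge(1-\varepsilon)\,\E N(T,\pi)
$$
uniformly for $T_0\le T\le\log q$, where $T_0=T_0(n,\varpi,\Delta)$.
\end{theorem}

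The first bound in \eqref{m1} also gives non-vanishing at any prescribed point.

\begin{corollary}
In the setting of Theorem \ref{moment}, for each $|t|\le\cL^3$ the harmonic proportion of $\pi\in\mathcal H_q$ with $L(\frac12+it,\pi)=0$ is $O(1/\theta)$.
\end{corollary}

\begin{remark}
No unproved hypothesis is assumed. The set $\mathcal Q$ is needed only to avoid possible Landau--Siegel zeros of cuspidal $L$-functions of degree at most $2\theta+5$. It contains all primes in $[Y,Y^2]$ for a sequence $Y\to\infty$, and all large primes if there are no such zeros. We do not remove the harmonic weights, and we do not obtain $100\%$ for a fixed $n$.
\end{remark}

\section{Preliminaries}

Given $\theta$, we choose in turn a small $\eta>0$, a small $\kappa>0$, a large $n$ and a large integer $B$, each in terms of the preceding ones. Then we let $q\to\infty$. Put
$$
N=q^{\theta+2},\quad J=2\theta+5,\quad z=q^\eta,\quad A=\eta/\kappa,\quad q^{\kappa/2}\le R\le q^\kappa .
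$$
We assume $2J\eta<1/100$. Note that $z\ge R^A$ and that $A$ is as large as we please. In Sections 2 and 3, the positive constants $c,C$ and the implied constants depend only on $\theta$, unless we say otherwise.

Write $-L'/L(s,\pi)=\sum\Lambda_\pi(m)m^{-s}$ and $\ell_\pi(m)=\Lambda_\pi(m)/\log m$. For a prime power $m$ coprime to $2q$, we regard $\ell(m)$ as a symmetric polynomial in $n$ Satake parameters. A \emph{Hecke series} is a formal sum $X=\sum_mX_m$, where $X_m$ is a linear combination of products $\ell(m_1)\cdots\ell(m_k)$ with $m_1\cdots m_k=m$. It has \emph{length} at most $Y$ if $X_m=0$ for $m>Y$. We put $X(s)=\sum X_mm^{-s}$. For example, $L=\exp\sum\ell(m)=\sum\lambda(m)$ specializes to $L(s,\pi)$ without its factor at $q$; the factor at $2$ equals $1$.

Let $\langle X,Y\rangle$ be the mean of $X\overline Y$ when the Satake parameters at the various primes are the eigenvalues of independent Haar-random elements of $U(n)$. Products of Schur polynomials form an orthonormal basis. For a function $b$ on prime powers, put
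$$
\nm b^2=\sum_m\frac{|b(m)|^2\Lambda(m)}{m\log m},\qquad
\mathbf e(b)=\exp\sum_m\frac{b(m)\ell(m)}{\sqrt m}.
$$
Then, with an absolute implied constant,
\begin{equation}\label{szego}
\|\mathbf e(b)\|^2\le\exp\nm b^2,\qquad
\|\mathbf e(b+b')-\mathbf e(b)\|\ll\nm{b'}\exp\nm b^2\quad(\nm{b'}\le\tfrac12).
\end{equation}
The first bound is an equality for the Hall inner product in infinitely many variables \cite[I.4]{Mac}, and passing to $n$ variables only deletes some Schur functions. The second follows from Cauchy's estimate for $\zeta\mapsto\mathbf e(b+\zeta b')$.

Next let $\cS$ be the set of unitary cuspidal representations of $GL(j,\A_\Q)$, $j\le J$, with central character trivial on $\R_+$ and analytic conductor at most $R$. We recall some standard facts; see \cite{PT, ST}. We have $|\cS|\ll R^C$. For $\sigma,\tau\in\cS$, the function $L(s,\sigma\times\tilde\tau)$ is entire except for a simple pole at $1$ when $\sigma=\tau$. Its trivial zeros have real part at most $1-c$, and $\Lambda_{\sigma\times\tilde\tau}(m)\ll m^{1-c}$. It has $O(1+r\log(R+|t|))$ zeros in $|s-1-it|\le r\le2$. Also $\Lambda_{\Pi\times\tilde\Pi}\ge0$ for every isobaric sum $\Pi$ of unitary cusp forms \cite[Lemma a]{HR}. Applying this to all sums $\Pi^{\boxplus k}\boxplus(\tau|\det|^{iy})^{\boxplus l}$ gives
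\begin{equation}\label{cs}
|\Lambda_{\Pi\times\tilde\tau}(m)|^2\le\Lambda_{\Pi\times\tilde\Pi}(m)\Lambda_{\tau\times\tilde\tau}(m).
\end{equation}

Let $\cZ_\sigma$ be the multiset of zeros $\rho=\beta+i\gamma$ of $\prod_{\tau\in\cS}L(s,\sigma\times\tilde\tau)$ with $\beta\ge\frac12$ and $|\gamma|\le R^3$. Put $x(\rho)=(1-\beta)\log R$. The log-free density theorem of Pascadi and Thorner \cite[\S1.3]{PT} and Brumley's zero-free region \cite{Br} give, respectively,
\begin{equation}\label{input}
\#\{\rho\in\cZ_\sigma:x(\rho)\le x\}\ll e^{Cx},\qquad x(\rho)\ge R^{-C}\quad(\rho\in\cZ_\sigma).
\end{equation}
We also need a form of the Deuring--Heilbronn phenomenon. Its proof combines the power sum arguments of \cite{LMO} and \cite{ST}.

\begin{lemma}\label{repel}
If $\rho_1,\rho_2$ are two different members of $\cZ_\sigma$, then $x(\rho_1)\gg e^{-Cx(\rho_2)}$.
\end{lemma}

\begin{proof}
Let $\rho_i=\beta_i+i\gamma_i$ belong to $L(s,\sigma\times\tilde\tau_i)$, and write $x_i=x(\rho_i)$. By \eqref{input} we may assume that $x_2/\log R$ is smaller than any given constant. For a product $F$ of shifted Rankin--Selberg $L$-functions, $k\ge2$ and $\re s>1$, Hadamard's factorization gives
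\begin{equation}\label{had}
S_k(s,F):=\sum_m\frac{\Lambda_F(m)(\log m)^{k-1}}{(k-1)!\,m^s}
=\sum_{\text{poles }\omega}\frac1{(s-\omega)^k}-\sum_{\text{all zeros }\rho}\frac1{(s-\rho)^k}.
\end{equation}
Put $\Pi=\sigma\boxplus\tau_1|\det|^{-i\gamma_1}$ and $D(s)=L(s,\Pi\times\tilde\Pi)$. Each pole $1+iy$ of $D$ can be matched with its own zero $\beta_1+iy$, coming from $\rho_1$ or $\bar\rho_1$. Call the other zeros \emph{free}.

Let $\rho=\beta+i\gamma$ be free, with $\beta\ge\frac12$ and $|\gamma|\le2R^3$. Since $\re\{S_{2l}(2,D)+S_{2l}(2+i\gamma,D)\}\ge0$, we have for all $l\ge1$
$$
\re\sum_{\rho'\text{ free}}\{(2-\rho')^{-2l}+(2+i\gamma-\rho')^{-2l}\}\ll l(1-\beta_1).
$$
By \cite[Theorem 4.2]{LMO}, if $|\zeta_1|=\max|\zeta_i|$ then $\re\sum\zeta_i^l\ge|\zeta_1|^l/8$ for some $l\le24\sum|\zeta_i/\zeta_1|$. So the left side is at least $(2-\beta)^{-2l}/8$ for some $l\ll\log R$, and
\begin{equation}\label{free}
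x_1\gg e^{-Cx(\rho)}.
\end{equation}
If $\tau_1=\sigma$ and $\gamma_1\ne0$, one copy of $\rho_1$ is free, so $x_1\gg1$. Otherwise, if $\tau_2\in\{\sigma,\tau_1\}$, then $\rho_2$ yields a free zero of real part $\beta_2$. In both cases we are done.

In the remaining case $F=L(s,\Pi\times\tilde\tau_2)$ is entire and vanishes at $\rho_2$. Put $x=x_2+1$ and $r=x/\log R$. By \eqref{free} we may assume that no free zero lies within $10^6r$ of $1+r$. There are $O(x)$ zeros of $F$ within $200r$ of $s_0=1+r+i\gamma_2$, and the others contribute $O(200^{-k}x)$ to $r^kS_k(s_0,F)$. The S\'os--Tur\'an inequality \cite{SoT} says that for at most $K$ numbers $\zeta_i$ there is $k\in[K,2K]$ with $|\sum\zeta_i^k|\ge(\max|\zeta_i|/50)^k$. Take $K$ to be a large constant multiple of $x$. Then $|r^kS_k(s_0,F)|\gg100^{-k}$ for some such $k$. By \eqref{cs} and \eqref{had},
$$
10^{-4k}\ll r^kS_k(1+r,D)\cdot r^kS_k(1+r,L(\cdot,\tau_2\times\tilde\tau_2))
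\ll(kx_1/x+10^{-6k}x)\,x .
$$
Hence $x_1\gg10^{-4k}/k$, as required.
\end{proof}

By Lemma \ref{repel} with $\sigma$ trivial, there is $c_0>0$ such that at most one $\rho\in\cZ_1$ has $x(\rho)<2c_0$. Call $R$ \emph{admissible} if $x(\rho)\ge c_0$ for all $\rho\in\cZ_1$. As with Maier's good moduli \cite{Mai}, there are arbitrarily large admissible $R$: if $R$ is not admissible, increase it until the offending zero has $x(\rho)=c_0$. We define $\mathcal Q$ as the set of primes $q$ for which $[q^{\kappa/2},q^\kappa]$ contains an admissible $R$, and we fix such an $R$.

Fix a smooth probability density $f_0$ with compact support in $(1,2)$, and put
$$
f(u)=\frac1{\log z}f_0\Big(\frac u{\log z}\Big),\qquad h(u)=u\sum_{k\ge1}\frac{f^{*k}(u)}k .
$$
Then $h(u)=0$ for $u\le\log z$. In terms of the convolution exponential,
\begin{equation}\label{renew}
\exp_*\big(-h(u)\,du/u\big)=\delta_0-f(u)\,du .
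\end{equation}
The Laplace transform of $h$ is $-\hat f'/(1-\hat f)$. Its only pole with real part at least $-c/\log z$ is a simple pole at $0$ with residue $1$. Hence $h$ has bounded derivatives and
\begin{equation}\label{h1}
h(u)=1+O(e^{-cu/\log z})\qquad(u\ge0).
\end{equation}

\begin{proposition}\label{weights}
There are numbers $a(m)\ll m$, supported on powers $m\ge z/2$ of primes $p>R$, $p\ne q$, such that
\begin{equation}\label{close}
\nm{a-h\circ\log}^2\ll e^{-cA}\log(1/\eta)+o(1)
\end{equation}
and the following holds. If $\sigma\in\cS$, $\varphi$ is smooth, $\varphi(u)=0$ for $u\ge\log N$, and $|\varphi^{(i)}(u)|\le R^i$ for $i\le B$ and $u\ge0$, then
\begin{equation}\label{exact}
\sum_m\frac{a(m)\ell_\sigma(m)}m\varphi(\log m)=\delta_{\sigma=1}\int h(u)\varphi(u)\frac{du}u+O_B(N^2R^{-B}).
\end{equation}
\end{proposition}

The point is that \eqref{close} does not depend on $B$. We put
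$$
E=\exp\Big(-\sum_ma(m)\ell(m)\Big).
$$

To state the orthogonality relation, let $G=GL(n)$, let $\cN$ be its upper unipotent subgroup, and let $\psi$ be the standard generic character. For $W\in C_c^\infty(\cN(\R)\backslash G(\R)/O(n),\psi)$ put $\Omega_W(\mu)=|\int W\overline{W_\mu}|^2$, where $W_\mu$ is the spherical Whittaker function of norm $1$ in the Kirillov model. This is continuous on
$$
\mathfrak X=\big\{\mu:\ \textstyle\sum\mu_i=0,\ \{\mu_i\}=\{-\bar\mu_i\},\ |\re\mu_i|\le\frac12-\frac1{n^2+1}\big\}/\mathfrak S_n,
$$
which contains every $\mu_\pi$ by \cite{LRS}. Let $\nu$ be the Whittaker--Plancherel measure \cite[Ch.~15]{Wa}. It is carried by the imaginary $\mu$, where it has an almost everywhere positive density, and $\nu(\Omega_W)=\int_{\R_+}\int W(g)\overline{W(yg)}\,dg\,d^\times y$. Let $\mathcal H_q^\infty$ be the family $\mathcal H_q$ with $\Delta=\infty$.

\begin{proposition}\label{orth}
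For each $W$ there are weights
$$
\omega_\pi=(1+o(1))\,c_qw_\pi\Omega_W(\mu_\pi)\ge0\qquad(\pi\in\mathcal H_q^\infty),
$$
with $c_q$ independent of $\pi$ and $W$, that have the following property. Let
$$
X=X^0\sum_mE_mm^{-1/2-it}\varphi(\log m),
$$
where $X^0$ has length at most $q^{3/5}$, $|t|\le\cL^3$, $\varphi^{(i)}\ll_i1$ for all $i$, and $\varphi(u)=0$ for $u\ge\theta\cL$. Let $Y$ be any Hecke series of length at most $N$. Then
$$
\sum_{\pi\in\mathcal H_q^\infty}\omega_\pi X(\pi)\overline{Y(\pi)}
=\nu(\Omega_W)\langle X,Y\rangle+O(q^{-10}\|X^0\|\,\|Y\|),
$$
where the implied constant may depend on all the fixed parameters.
\end{proposition}

The choice $X=Y=1$ is allowed. Replacing $W$ by its images under powers of the Casimir operator, we get
\begin{equation}\label{tail}
\sum_\pi\omega_\pi(1+\|\mu_\pi\|)^k\ll_{k,W}1 .
\end{equation}

\begin{lemma}\label{sharp}
Let $G_q(\pi)\ge0$. If $\limsup\sum_\pi\omega_\pi G_q(\pi)\le D\,\nu(\Omega_W)$ for every $W$, then $\limsup\E G_q\le D$.
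\end{lemma}

\begin{proof}
Convolving $W$ with a compactly supported smooth spherical function multiplies $\Omega_W$ by the squared modulus of its spherical transform. These transforms are dense in $C_0(\mathfrak X)$ by the Stone--Weierstrass theorem, and at each point of $\mathfrak X$ some $\Omega_W$ is positive. With a partition of unity we obtain $\limsup c_q\sum_\pi w_\pi\phi(\mu_\pi)G_q(\pi)\le D\nu(\phi)$ for all $0\le\phi\in C_c(\mathfrak X)$. In the same way $c_q\sum_\pi w_\pi\phi(\mu_\pi)\to\nu(\phi)$. Finally, the ball $\|\mu\|\le\Delta$ has positive $\nu$-measure and null boundary.
\end{proof}

\section{Proof of Proposition \ref{weights}}

Put $y_\sigma^*=\sum_{\rho\in\cZ_\sigma}e^{-Ax(\rho)/2}$, and let $y_\sigma$ be the part of this sum coming from $L(s,\sigma)$. We claim that
\begin{equation}\label{rows}
\sum_{\sigma\in\cS}y_\sigma\ll e^{-cA},\qquad 1-y_\sigma^*\ge\max(y_\sigma,R^{-C}).
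\end{equation}
By \eqref{input}, the zeros with $x(\rho)\ge x$ contribute $O(e^{-Ax/4})$ to $y_\sigma^*$. This gives the first bound, since $\sum y_\sigma=y_1^*$ and $R$ is admissible.

For the second, let $x_1$ be the least value of $x(\rho)$ on $\cZ_\sigma$, and let $c_1<c_0$ be a small constant. If $x_1\ge c_1$, then $y_\sigma\le y_\sigma^*\le\frac12$. If $x_1<c_1$, the corresponding zero does not belong to $L(s,\sigma)$, and it contributes at most $1-x_1/2$. By Lemma \ref{repel} all other zeros have $x(\rho)\gg\log(1/x_1)$, so for large $A$ they contribute at most $x_1/4$ in total. Thus $1-y^*_\sigma\ge x_1/4\ge y_\sigma$, and \eqref{input} completes the proof of \eqref{rows}.

Take a partition of unity on $\R$ by smooth functions $\chi\ge0$, supported on intervals of length $2R^{-2}$, which are translates of a fixed function dilated by $R^{-2}$. Consider one whose support meets $[\log z,\log N]$, say at $u_\chi$. On this support $u\ge\frac12A\log R$. For polynomials $P_\sigma$ of degree less than $B$, put
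$$
\|P_\sigma\|^2=\int\chi|P_\sigma|^2,\qquad
F(m)=\sum_{\sigma\in\cS}P_\sigma(\log m)\frac{\Lambda_\sigma(m)}{\Lambda(m)}.
$$
We view $F$ in the Hilbert space with norm $\|F\|^2=\sum'\chi(\log m)|F(m)|^2\Lambda(m)/m$, where $\sum'$ runs over powers of primes $p>R$, $p\ne q$. At these primes all $\sigma\in\cS$ are unramified.

For $\phi=\chi P_\sigma\overline{P_\tau}$, the explicit formula reads
\begin{multline}\label{explicit}
\sideset{}{'}\sum_m\frac{\Lambda_{\sigma\times\tilde\tau}(m)}m\phi(\log m)\\
=\delta_{\sigma=\tau}\int\phi-\sum_\rho\int\phi(u)e^{(\rho-1)u}du+O_B(R^{-cA}\|P_\sigma\|\|P_\tau\|),
\end{multline}
where $\rho$ runs over the zeros of $L(s,\sigma\times\tilde\tau)$ in $\cZ_\sigma$. To justify the error term, note that $\phi^{(i)}\ll_{i,B}R^{2i+2}\|P_\sigma\|\|P_\tau\|$. Zeros with $|\gamma|>R^3$ are removed by repeated integration by parts. The trivial zeros, the zeros with $\beta<\frac12$ and the $O(R)$ omitted prime powers contribute $O_B(R^Cz^{-c}\|P_\sigma\|\|P_\tau\|)$.

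Sum \eqref{explicit} over $\sigma$ and $\tau$, and use $2\|P_\sigma\|\|P_\tau\|\le\|P_\sigma\|^2+\|P_\tau\|^2$. By \eqref{rows}, the error terms can be absorbed and we get
\begin{equation}\label{gram}
\|F\|^2\ge\frac12\sum_\sigma(1-y_\sigma^*)\|P_\sigma\|^2 .
\end{equation}
In particular $F$ determines the $P_\sigma$. Now consider the linear functional
$$
\mathcal D(F)=\int\chi(u)\frac{h(u)}uP_1(u)\,du-\sideset{}{'}\sum_m\chi(\log m)\frac{h(\log m)}{\log m}F(m)\frac{\Lambda(m)}m .
$$
The explicit formula with $\tau=1$ gives
$$
\mathcal D(F)\ll u_\chi^{-1}\Big(\int\chi\Big)^{1/2}\sum_\sigma\big(y_\sigma+O_B(R^{-cA})\big)\|P_\sigma\| .
$$
By Cauchy's inequality, \eqref{rows} and \eqref{gram}, we obtain $|\mathcal D(F)|^2\ll e^{-cA}u_\chi^{-2}(\int\chi)\|F\|^2$ for large $q$. By the Riesz representation theorem there is a function $b_\chi$ with $\|b_\chi\|^2\ll e^{-cA}u_\chi^{-2}\int\chi$ such that
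\begin{equation}\label{poly}
\sideset{}{'}\sum_m\chi(\log m)\Big(\frac{h(\log m)}{\log m}+b_\chi(m)\Big)\frac{\Lambda_\sigma(m)}mP(\log m)
=\delta_{\sigma=1}\int\chi hP\,\frac{du}u
\end{equation}
for all $\sigma\in\cS$ and all $P$ of degree less than $B$. This identity has no error term.

Take $b_\chi=0$ for the other $\chi$. Define $a(m)=h(\log m)+\log m\sum_\chi\chi(\log m)b_\chi(m)$ for the $m$ occurring in $\sum'$, and $a(m)=0$ otherwise. The omitted prime powers contribute $o(1)$ to \eqref{close}, and the rest contribute
$$
\ll\sum_\chi u_\chi\|b_\chi\|^2\ll e^{-cA}\int_{\log z}^{\log N}\frac{du}u .
$$
This proves \eqref{close}, and hence $a(m)\ll m$. On the support of each $\chi$, the function $\varphi$ differs from a Taylor polynomial by $O_B(R^{-B})$. Summing \eqref{poly} over $\chi$ gives \eqref{exact}. \qed

\section{Proof of Proposition \ref{orth}}

In this section the constants may depend on all fixed parameters, but exponents written $O(1)$ depend neither on $B$ nor on orders of differentiation. A quantity is \emph{negligible} if it is smaller than any prescribed power of $q^{-1}$ once $B$ is large enough. We assume $\|X^0\|=\|Y\|=1$.

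Let $V=\Q^n$ and let $P\subset G$ be the stabilizer of the column vector $e_1$. An element $g\in G(\A)$ defines the lattice $L_g=V\cap g\widehat\Z^n$, with norm $|v|=\|g_\infty^{-1}v\|$. The Hecke operator $T_m$, with eigenvalue $\lambda_\pi(m)$, is $m^{-(n-1)/2}$ times the sum over sublattices of index $m$. Let $T_Y$ be the Hecke operator with eigenvalue $Y(\pi)$. Put $K_p=G(\Z_p)$ for $p\ne q$, and $K_q=\{k\in G(\Z_q):ke_1\equiv e_1\bmod q\}$. Up to the outer automorphism, $K_q$ is the usual newform subgroup.

Define a $\psi$-Whittaker function $\mathbf W=W\otimes\bigotimes_pW_p$ as follows. For $p\ne2$, $W_p$ is supported on $\cN(\Q_p)K_p$ and equals $1$ on $K_p$. For $p=2$, $W_2$ is a Whittaker function of $\varpi$ with $W_2(1)\ne0$, restricted to $|\det|=1$; it has compact support modulo $\cN(\Q_2)$. Put
$$
F_Y(g)=\sum_{\gamma\in\cN(\Q)\backslash P(\Q)}(T_Y\mathbf W)(\gamma g),\qquad
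\mathcal P_Y(g)=\int_{\R_+}\sum_{\gamma\in P(\Q)\backslash G(\Q)}F_Y(y\gamma g)\,d^\times y .
$$
As $\varpi$ is supercuspidal, $W_2$ is killed by right averaging over a large compact open subgroup of any proper unipotent radical. Therefore $\mathcal P_Y$ is cuspidal, and $F_Y$ has zero constant term along each such radical contained in $P$.

Only $\pi\in\mathcal H_q^\infty$ occur in $\mathcal P_1$. Indeed, the central character is even at $\infty$ and odd at $2$, so $\pi_q$ is ramified. By unfolding, the inner product of $\mathcal P_1$ with a cusp form is the pairing of $\mathbf W$ with its Whittaker function. By the Rankin--Selberg formula for the Petersson norm \cite[\S4]{JS}, the $\pi$-component of $\mathcal P_1$ has squared norm proportional to $(1+o(1))w_\pi\Omega_W(\mu_\pi)$. Here the local factor at $2$ is nonzero and unchanged by unramified twists. The factor at $q$ is $1+o(1)$, by the formula for the newvector \cite{Mi} and the bounds of \cite{LRS}.

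Let $\omega_\pi$ be this squared norm divided by $v_q=\prod_p\|W_p\|^2=q^{O(1)}$. Since $\mathcal P_Y=T_Y\mathcal P_1$, Parseval's identity and unfolding give
\begin{equation}\label{unfold}
v_q\sum_\pi\omega_\pi X(\pi)\overline{Y(\pi)}
=\int_{\R_+}\int_{P(\Q)\backslash G(\A)}F_X(g)\sum_{\gamma\in P(\Q)\backslash G(\Q)}\overline{F_Y(y\gamma g)}\,dg\,d^\times y .
\end{equation}
By the Bruhat decomposition of $P$, the Whittaker coefficient of $F_Y$ is $T_Y\mathbf W$. By Shintani's formula \cite{Sh}, the Hecke operators attached to the Schur polynomials send $W_p/\|W_p\|$ to an orthonormal system. So $\gamma=1$ contributes $v_q\nu(\Omega_W)\langle X,Y\rangle$, which is the main term.

If $F_Y(g)\ne0$, then $L_g$ contains, with index at most the length of $Y$, a lattice from a fixed compact set of lattices. Moreover, for a fixed integer $c$,
\begin{equation}\label{supp}
e_1\in2^{-c}L_g,\qquad |e_1|\ll1,\qquad g_q^{-1}e_1\equiv e_1\bmod q .
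\end{equation}
The successive minima $s_1\le\dots\le s_n$ of $L_g$ therefore satisfy $s_n\ll1$ and $s_1\cdots s_n\gg N^{-1}$. The function $F_Y$, each of its right derivatives, and the volume of its support are $\ll q^{O(1)}$. All this applies to $F_X$ as well.

Suppose that $\gamma\ne1$ contributes to \eqref{unfold}. Comparing covolumes gives $y^{\pm n}\ll N$. By \eqref{supp}, $\gamma^{-1}e_1-e_1$ is a nonzero vector of $2^{-c}qL_g$ of length $O(N^{1/n})$. Hence $s_1\le q^{-3/4}$. There are $q^{O(1)}$ such $\gamma$ for each $g$, so it remains to prove the following.

\begin{lemma}\label{deep}
If $L=L_g$ has $s_1\le q^{-3/4}$, then $F_X(g)$ is negligible.
\end{lemma}

\begin{proof}
We may assume $F_X(g)\neq0$. Put $\delta=1/(4n(n+1))$ and $\xi=q^{-(\theta+3)/n}$. For a subspace $U\subset V$, write $L/U$ for the image of $L$ in $V/U$. Let $s_{\min}$ and $s_{\max}$ denote the first and last minima of a lattice. We shall often use that a vector of length $l$ in $L/U$ lifts to a vector of $L$ of length at most $l+ns_{\max}(L\cap U)$.

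\emph{Step 1: constant terms.} Let $0\ne U\subset U^\sharp\ne V$ be subspaces with $e_1\in U^\sharp$. Let $\cU=1+\operatorname{Hom}(V/U^\sharp,U)\subset P$, and let $F^\flat$ denote the constant term of $F$ along $\cU$. By \eqref{supp}, $u\mapsto F_X(ug)$ is a function on the real torus with period lattice $2^{c'}\operatorname{Hom}(L/U^\sharp,L\cap U)$, where $c'$ is fixed. Its derivatives are $\ll q^{O(1)}$, and its nonzero frequencies have length $\gg s_{\min}(L/U^\sharp)/s_{\max}(L\cap U)$. Thus
\begin{equation}\label{ct}
F_X(g)-F_X^\flat(g)\ \text{ is negligible if }\ s_{\min}(L/U^\sharp)\ge q^\delta s_{\max}(L\cap U).
\end{equation}

\emph{Step 2: the choice of $U$.} One of the intervals $[\xi q^{2i\delta},\xi q^{2(i+1)\delta})$, $0\le i\le n$, contains no successive minimum. It lies between $s_1$ and $s_n\gg N^{-1/n}$. Let $U_0$ be spanned by the vectors of $L$ whose lengths lie below this interval. If $e_1\in U_0$, then \eqref{ct} applies with $U=U^\sharp=U_0$, and $F_X^\flat=0$ by cuspidality. We may therefore assume that
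\begin{equation}\label{notspan}
e_1\text{ is not in the span of the vectors of $L$ shorter than }\xi .
\end{equation}

Since $s_1\cdots s_n\gg N^{-1}$, we have $s_J>q^{-1/2}$. So there is $j<J$ with $s_j\le q^{-1/2}$ and $s_{j+1}\ge q^{1/(4J)}s_j$. Let $U$ be the $j$-dimensional space spanned by the vectors of length at most $s_j$. Then
\begin{equation}\label{covol}
\operatorname{covol}(L\cap U)\ll q^{-3/4},\qquad s_{\min}(L/U)\gg s_{j+1}.
\end{equation}
By \eqref{notspan}, $e_1\notin U$. Put $U^\sharp=U+\Q e_1$, and let $\bar v$ generate $(L\cap U^\sharp)/U$. By \eqref{notspan} and \eqref{supp}, $\xi\ll|\bar v|\ll1$. Hence the image of $2^ce_1$ in $L/U$ is $\pm r\bar v$ with $1\le r\ll\xi^{-1}$.

Consider the primitive rank two sublattice of $L/U$ containing $\bar v$ and a lift of a shortest vector of $L/U^\sharp$. Its covolume is $\ll s_{\min}(L/U^\sharp)$. Its first minimum is $\gg s_{j+1}$, and its second is $\gg\xi$ by \eqref{notspan}. So $s_{\min}(L/U^\sharp)\gg\xi q^{1/(4J)}s_j$. As $n$ is large, \eqref{ct} applies, and it suffices to bound $F_X^\flat(g)$.

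\emph{Step 3: transfer to $GL(j)$.} Multiplying $g$ by an element of $P(\Q)$, we may assume that $e_2,\dots,e_{j+1}$ is a basis of $L\cap U$ and that $e_{j+2},\dots,e_n\in L$ lift a basis of $L/U^\sharp$. Then $g_p\in G(\Z_p)$ for $p\nmid2r$, and $2^crg_p^{\pm1}$ is integral for all $p$. Put
$$
U'=\langle e_1,e_{j+2},\dots,e_n\rangle,\qquad H=GL(U),\qquad H'=GL(U').
$$
The group $H$ lies in $P$ and normalizes $\cU$. Multiplying $g$ by an element of $\cU(\R)$, we may also assume that $U'_\R$ contains the orthogonal complement of $U^\sharp_\R$. The projection onto $U$ along $U'$ then has norm $|e_1|/\operatorname{dist}(e_1,U_\R)\ll\xi^{-1}$.

Let $p>R$, $p\ne q$. Then $p\nmid2r$, and we may take $g_p=1$. Let $L_1\subset U_p$ and $L_2\subset U'_p$ be lattices, with $e_1$ primitive in $L_2$. A sublattice of $L_1\oplus L_2$ is given by sublattices $L_1',L_2'$ and a homomorphism $L_2'\to L_1/L_1'$. By \eqref{supp}, only sublattices containing $e_1$ matter. For these, $e_1\in L_2'$ and the homomorphism kills $e_1$. There are $[L_1:L_1']^{n-j-1}$ such homomorphisms, and each resulting lattice is a $\cU(\Q_p)$-translate of $L_1'\oplus L_2'$. So, for $m$ composed of such primes, $T_m$ acts on our constant terms as
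$$
\sum_{de=m}d^\iota e^{\iota'}T_d^HT_e^{H'},
$$
with real $\iota,\iota'$ depending only on $n$ and $j$. Taking logarithms of generating series, $\ell(m)$ acts as $m^\iota\ell^H(m)+m^{\iota'}\ell^{H'}(m)$. Since $E$ is the exponential of a linear form in the $\ell(m)$, it follows that $E_m$ acts as $\sum_{de=m}d^\iota e^{\iota'}E_d^HE_e^{H'}$.

Choose $k_0\in H(\R)$ so that $k_0^{-1}g$ induces the standard norm on $U$. Expand the operators $E_e^{H'}$ into cosets $k'$. Then $F_X^\flat(g)$ is a sum of $q^{O(1)}$ terms $(\mathcal T\Psi)(k_0)$, with coefficients $q^{O(1)}$, where
$$
\Psi(k)=F_{X^0}^\flat(kk'k_0^{-1}g),\qquad
\mathcal T=\sum_dd^{\iota-1/2-it}\varphi_1(\log d)E_d^H,
$$
and $\varphi_1$ is a translate of $\varphi$ to the left. The function $\Psi$ lives on $H(\Q)\backslash H(\A)$. It is invariant under a principal congruence subgroup of level $O(r^2)$, with prime factors dividing $2r$. It is supported where $\log|\det|$ lies in an interval of length $O(\cL)$. By the bound on the projection, its right derivatives of order $i$ are $\ll_iq^{O(1)}\xi^{-i}$.

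Since $X^0$ has length at most $q^{3/5}$, every lattice in the support of $F_{X^0}$ meets $U$ in a lattice of covolume $\gg q^{-3/5}$. By \eqref{covol}, only $d\gg q^{3/20}$ contribute to $(\mathcal T\Psi)(k_0)$. Inserting a smooth cutoff, we may assume that
\begin{equation}\label{long}
\varphi_1(u)=0\qquad(u\le\cL/10).
\end{equation}

\emph{Step 4: the spectrum of $GL(j)$.} Let $\Delta_H=1-\sum D_i^2$, where $D_i$ runs over the standard basis of $\mathfrak{gl}_j(\R)$. The injectivity radius at $k_0$ is $\gg q^{-O(1)}$. By Sobolev's inequality it is enough to show that $\|\Delta_H^{J^2}\mathcal T\Psi\|_2$ is negligible.

The norm of $\mathcal T$ is trivially $q^{O(1)}$, and $\|\Delta_H^i\Psi\|_2\ll_iq^{O(1)}\xi^{-2i}$. So the part of the spectrum where $\Delta_H>\xi^{-4}$ is negligible. For the rest we use the spectral decomposition of Langlands and M\oe glin--Waldspurger \cite{MW}. The Hecke eigenvalues that occur are those of sums $\boxplus_i\sigma_i|\det|^{\zeta_i}$, with $\sigma_i$ unitary cuspidal, normalized as in $\cS$, and $|\re\zeta_i|\le J$. The infinitesimal character is bounded by a power of $\xi^{-1}$. The conductor of $\sigma_i$ is at most the $j$-th power of the level \cite{MY}. Thus $|\zeta_i|$ and the analytic conductor of $\sigma_i$ are $\ll\xi^{-C}$, where $C$ depends only on $J$. As $n$ is large in terms of $\theta$ and $\kappa$, they are at most $R^{1/2}$. In particular $\sigma_i\in\cS$.

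On such a representation the eigenvalue of $\mathcal T$ is
$$
\sum_k\frac{(-1)^k}{k!}\sum_{m_1,\dots,m_k}\varphi_1(\log(m_1\cdots m_k))\prod_{l\le k}\Big(\frac{a(m_l)}{m_l}\sum_i\ell_{\sigma_i}(m_l)m_l^{c_i}\Big),
$$
with $\re c_i\ll1$ and $|c_i|\le R/2$. Only $k\ll\theta/\eta$ occur, because $m_l\ge z/2$. Apply \eqref{exact} to each variable in turn, and then use \eqref{renew}. Up to $O_B(q^{O(1)}R^{-B})$, the eigenvalue is the integral of $\varphi_1$ against the convolution of the measures
$$
\delta_0-e^{c_iu}f(u)\,du\qquad(i\text{ such that }\sigma_i=1).
$$
This convolution is supported in $[0,2J\log z]$, where $\varphi_1$ vanishes by \eqref{long}. So the eigenvalue is negligible. This proves the lemma and Proposition \ref{orth}.
\end{proof}

\section{Proof of Theorem \ref{moment}}

Fix smooth functions $w,w_1:\R\to[0,1]$. We require $w=1$ on $(-\infty,1]$, $w=0$ on $[\theta,\infty)$ and $w'\ll1/\theta$. We require $w_1=1$ on $(-\infty,\frac1{100}]$ and $w_1=0$ on $[\frac1{50},\infty)$. Define
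\begin{gather*}
S^*=\exp\Big(-\sum_{m\le q^{\sqrt\eta}}(1-h(\log m))\ell(m)\Big),\qquad
S=\sum_mS_m^*\,w_1\Big(\frac{\log m}\cL\Big),\\
M=\sum_m(SE)_m\,w\Big(\frac{\log m}\cL\Big),\qquad
M^0=\sum_m(L^{-1})_m\,w\Big(\frac{\log m}\cL\Big).
\end{gather*}
Our mollifier is $M$, and $M^0$ is the usual one. We have $(LM)_m=0$ for $1<m<z/2$. Since $a(m)\ll m$ and $|\ell_\pi(m)|\le n\sqrt m$, the Dirichlet series of $M$ and $LM$ have bounded absolute sums at $s=3$. This gives the bound on the coefficients and the assertion for $\re s\ge10$.

We first work in the random model. Write $X[x]=X(\frac12+x/\cL)$.

\begin{lemma}\label{model}
Let $\re\omega=\re\omega'=3$ and $\delta_1>0$. If $\eta$ and then $\kappa$ are small enough in terms of $\theta$ and $\delta_1$, then for all $n$ and large $q$
$$
\|M[0]\|\ll_\theta\cL^C,\quad\|L[\omega]M^0[0]\|\ll_\theta|\omega|^C,\quad
\|L[\omega](M-M^0)[0]\|\le\delta_1|\omega|^C,
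$$
with $C$ absolute. Moreover
\begin{equation}\label{limit}
\lim_{q\to\infty}\langle L[\omega]M^0[0],L[\bar\omega']M^0[0]\rangle
=\frac12+\frac1{\omega+\omega'}\int_0^\infty(\omega\omega'w^2+w'^2)\,du .
\end{equation}
\end{lemma}

\begin{proof}
Put $\hat w(x)=\int w(u)e^{xu}du$, and define $\hat w_1$ similarly. Both decay rapidly on vertical lines and continue meromorphically, with one simple pole, at $0$, of residue $1$. Then
$$
M[0]=\frac1{2\pi i}\int_{(1)}\hat w(x)(SE)[x]\,dx,\qquad
M^0[0]=\frac1{2\pi i}\int_{(1)}\hat w(x)L^{-1}[x]\,dx .
$$
We have $L[\omega]L^{-1}[x]=\mathbf e(b_0)$ with $b_0(m)=m^{-\omega/\cL}-m^{-x/\cL}$. Chebyshev's estimate gives $\nm{b_0}^2\ll\log(|\omega|+|x|)$, so \eqref{szego} gives the second bound.

Next, $S^*E=\exp(-\sum(1+b(m))\ell(m))$, where
$$
b(m)=a(m)-h(\log m)+(h(\log m)-1)\delta_{m>q^{\sqrt\eta}}.
$$
By \eqref{h1} and \eqref{close}, $\nm b$ is as small as we please. By \eqref{szego},
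$$
\|L[\omega](S^*E-L^{-1})[x]\|\ll\nm b\,(|\omega|+|x|)^C .
$$
To pass from $S^*$ to $S$, write
$$
(S-S^*)[x]=\frac1{2\pi i}\int_{(-1/\sqrt\eta)}\hat w_1(y)S^*[x+y]\,dy .
$$
On this line $\hat w_1(y)\ll_ke^{-1/(100\sqrt\eta)}|y|^{-k}$. Replacing $S^*[x]$ by $S^*[x+y]$ changes the argument of $\mathbf e$ by $O(\min(1,|y|\log m/\cL))$, and only for $m\le q^{\sqrt\eta}$. The change has $\nm\cdot^2\ll\log|y|$. Hence
$$
\|L[\omega]((S-S^*)E)[x]\|\ll e^{-1/(100\sqrt\eta)}(|\omega|+|x|)^C,
$$
and the third bound follows. The same argument without $L[\omega]$ has $\nm{b_0}^2\ll\log\cL$ and gives the first bound.

For \eqref{limit}, expand $\langle L[\omega]L^{-1}[x],L[\bar\omega']L^{-1}[\bar y]\rangle$ as an Euler product. The factor at $p\nmid2q$ is
$$
1+(p^{-\omega/\cL}-p^{-x/\cL})(p^{-\omega'/\cL}-p^{-y/\cL})p^{-1}+O_n(p^{-2}),
$$
and it tends to $1$ for each fixed $p$. Comparison with the corresponding ratio of four zeta functions shows that the product tends to
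$$
\frac{(\omega+y)(\omega'+x)}{(\omega+\omega')(x+y)} .
$$
Use dominated convergence and $1/(x+y)=\int_0^\infty e^{-(x+y)u}du$. The limit in \eqref{limit} is then $(\omega+\omega')^{-1}\int_0^\infty(\omega w-w')(\omega'w-w')\,du$, as claimed.
\end{proof}

Now fix $W$ with $\nu(\Omega_W)=1$, and let $s=\frac12+it$. The Euler factor at $q$ is $1+o(1)$ near the critical line, so we omit it and work with the series $L$. Let $\epsilon>0$ be small in terms of $n$ and $\theta$. Write $\sum'$ for the $\omega_\pi$-weighted sum over $\|\mu_\pi\|\le q^\epsilon$. By \eqref{tail}, this restriction may be added or removed freely for quantities of size $q^{O(1)}$. Put
$$
\mathcal G(\alpha)=\sideset{}{'}\sum|L(s+\alpha/\cL)M(s)|^2,\qquad
\Theta=\sup_{|\re\alpha|\le2}\mathcal G(\alpha)\exp(-|\operatorname{Im}\alpha|^{1/3}).
$$
By the convexity bound $\Theta$ is finite, and the range $|\operatorname{Im}\alpha|>\cL^4$ contributes $o(1)$ to the supremum.

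Let $\alpha=\alpha_1+i\alpha_2$ with $|\alpha_1|\le2$ and $|\alpha_2|\le\cL^4$. For $\|\mu_\pi\|\le q^\epsilon$, consider the entire function
$$
\Xi(\omega)=e^\omega L\Big(s+\frac{\omega+i\alpha_2}\cL\Big)\overline{L\Big(s+\frac{\bar\omega+i\alpha_2}\cL\Big)} .
$$
The functional equation reads $\Xi(-\omega)=\gamma(\omega)\Xi(\omega)$, where $\gamma$ collects the gamma factors, the conductor at $2$ and the Euler factors at $q$. In the strip $|\re\omega|\le3$ it is holomorphic and polynomially bounded, and $|\gamma|=1$ on the imaginary axis. Stirling's formula gives, in this strip,
\begin{equation}\label{gamma}
\gamma(\omega)-1\ll_n\epsilon(1+|\omega|)\qquad(|\omega|\le\cL^4).
\end{equation}
Fix an even smooth probability density $k$ supported in $[-\frac1{10},\frac1{10}]$ such that $\Phi(\omega)=\int k(u)e^{\omega u}du\ll\exp(-|\omega|^{1/2})$ in vertical strips. Such functions exist by Ingham's theorem. Put
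$$
I(x)=\frac1{2\pi i}\int_{(3)}\Xi(\omega)\frac{\Phi(\omega-x)}{\omega-x}\,d\omega .
$$
Moving the contour to $\re\omega=-3$, we find
\begin{equation}\label{afe}
\Xi(\alpha_1)=I(\alpha_1)+I(-\alpha_1)+\frac1{2\pi i}\int_{(3)}(\gamma(\omega)-1)\Xi(\omega)\frac{\Phi(\omega+\alpha_1)}{\omega+\alpha_1}\,d\omega .
\end{equation}
Multiply by $|M(s)|^2$ and apply $\sum'$. Move the last integral to one of the lines $\re\omega=0,1$ at distance at least $\frac12$ from $-\alpha_1$, picking up a residue if necessary. By \eqref{gamma}, it contributes $O_n(\epsilon\Theta\exp|\alpha_2|^{1/3})+o(1)$.

By the support of $k$, each $I(\pm\alpha_1)$ is a combination, with bounded coefficients, of terms $\lambda(m)\overline{\lambda(m')}$ with $mm'\le q^{11/10}$. One of $m,m'$ is at most $q^{11/20}$, say $m$. Since $S$ has length at most $q^{1/50}$, the product $\lambda(m)M(s)$ is a sum of at most $q^{1/50}$ series $X$ of the form allowed in Proposition \ref{orth}. Take $Y=\lambda(m')M(s)$ there. The twist by $m^{-it}$ is an isometry of the model, so
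\begin{multline}\label{diag}
\sideset{}{'}\sum I(x)|M(s)|^2\\
=\frac1{2\pi i}\int_{(3)}\langle L[\omega+i\alpha_2]M[0],L[\bar\omega+i\alpha_2]M[0]\rangle\frac{e^\omega\Phi(\omega-x)}{\omega-x}\,d\omega+o(1)
\end{multline}
for $x=\pm\alpha_1$. By Lemma \ref{model} this is $\ll_\theta(1+|\alpha_2|)^{2C}$. Thus $\Theta\le O_\theta(1)+O_n(\epsilon\Theta)$, which gives $\Theta\ll_\theta1$.

Now let $|\alpha|\le1$, and take $\delta_1$ and $\epsilon$ small enough. At a cost of at most $1/\theta$, we may drop the last term of \eqref{afe} and insert \eqref{limit} in \eqref{diag}. This gives $\mathcal G(\alpha)\ll\theta$. For $\alpha=0$ the main term is
$$
\frac1{2\pi i}\int_{(3)}\Big(1+\omega\int_0^\infty w^2+\frac1\omega\int_0^\infty w'^2\Big)e^\omega\Phi(\omega)\frac{d\omega}\omega=1+\int_0^\infty w'^2 .
$$
Hence $\mathcal G(0)=1+O(1/\theta)$.

It remains to find the first moment. For $\|\mu_\pi\|\le q^\epsilon$, the functional equation expresses $L(s,\pi)$, with error $O(q^{-1})$, as its Dirichlet series smoothly truncated at $q^{1+2n\epsilon}$. As $\lambda_\pi(q)\ll q^{1/2-1/(n^2+1)}$, the multiples of $q$ contribute $O(q^{-\epsilon})$. These errors are harmless, since $\sum'|M(s)|^2\ll\cL^{2C}$ by Proposition \ref{orth} and Lemma \ref{model}. The remaining polynomial times $M(s)$ has length at most $N$ and constant term $1$. Proposition \ref{orth} with $X=1$ gives $\sum'L(s)M(s)=1+o(1)$, and so $\sum'|L(s)M(s)-1|^2\ll1/\theta$.

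These bounds hold for every $W$ and along any sequence of permitted $t$ and $\alpha$. Lemma \ref{sharp} turns them into \eqref{m1} and \eqref{m2}. \qed

\section{Proof of Theorem \ref{zeros}}

Apply Theorem \ref{moment}, and put $F(s)=L(s,\pi)M(s,\pi)$ and $s_0=\frac12+10T$, where $1\le T\le\cL$. Then $F(s_0)=1+o(1)$, and $F(s)\ll(q|s|)^{O(1)}$ for $\re s\ge\frac12$. Let $dP(t)=10T\,dt/(\pi(100T^2+t^2))$ be the Poisson measure at $s_0$. The Poisson--Jensen inequality gives
$$
\sum_{\beta>1/2}\log\Big|\frac{s_0-1+\bar\rho}{s_0-\rho}\Big|\le\int_{|t|\le\cL^3}\log|F(\tfrac12+it)|\,dP(t)+o(1),
$$
where $\rho$ runs over zeros of $L(s,\pi)$. Each term on the left is positive, and it is $\gg(\beta-\frac12)/T$ when $|\gamma|\le T$. Write $2\log x=x^2-1-\phi(x)$, so that $\phi\ge0$. Averaging and using \eqref{m1}, we obtain
\begin{equation}\label{jensen}
\E\sum_{\beta>1/2,\ |\gamma|\le T}(\beta-\tfrac12)+\E\int_{-2T}^{2T}\phi(|F(\tfrac12+it)|)\,dt\ll\frac T\theta .
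\end{equation}

Put $\delta=\theta^{-1/2}$. By \eqref{jensen} and the symmetry $\rho\mapsto1-\bar\rho$, the average number of zeros with $|\gamma|\le T$ and $|\beta-\frac12|\ge\delta/(2\cL)$ is $\ll T\cL/(\delta\theta)=\delta T\cL$.

Let $k(t)$ be the number of zeros within $\delta/\cL$ of $s=\frac12+it$. Consider a zero with $|\beta-\frac12|<\delta/(2\cL)$ that is multiple or off the line. Whenever $|t-\gamma|\le\delta/(2\cL)$, it is counted by $k(t)$, and $k(t)\ge2$. So the number of such zeros with $|\gamma|\le T$ is at most
\begin{equation}\label{count}
\frac\cL\delta\int_{|t|\le2T,\ k(t)\ge2}k(t)\,dt .
\end{equation}
Let $Z(t)$ be the mean of $|L(s+\alpha/\cL,\pi)M(s,\pi)|^2$ over the circle $|\alpha|=1$. Then $\E Z(t)\ll\theta$ by \eqref{m2}. Jensen's formula for $L(\cdot,\pi)$ on the disc of radius $1/\cL$ about $s$ gives
$$
\delta^{-2k(t)}\le Z(t)/|F(s)|^2 .
$$
Suppose $k=k(t)\ge2$. If $|F(s)|\ge\frac12$, then $k\ll\delta^{4-2k}\ll\delta^4Z(t)$. If $|F(s)|<\frac12$, take logarithms and use $\log Z\le4\log(1/\delta)+\delta^4Z$ together with $\phi(x)\gg1+\log(1/x)$ for $x<\frac12$. In both cases
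$$
k(t)\ll\delta^4Z(t)+\phi(|F(s)|).
$$
By \eqref{jensen}, the average of \eqref{count} is $\ll T\cL(\delta^3\theta+1/(\delta\theta))\ll\delta T\cL$. Altogether,
$$
\E\big(N(T,\pi)-N_0^*(T,\pi)\big)\ll\theta^{-1/2}\,T\log q
$$
with an absolute implied constant. On the other hand, $N(T,\pi)\ge\frac14T\log q$ for $T_0\le T\le\log q$, by \cite[Theorem 5.8]{IK}. Taking $\theta$ to be a large multiple of $\varepsilon^{-2}$ completes the proof. \qed

\end{document}
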